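\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\title{Constellations and hypermaps with arbitrary face degrees, from fixed to linear genus.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $m\geq2$, we give asymptotic equivalents for the numbers of rooted $m$-constellations and $m$-hypermaps with $n$ black faces, genus $g$ and prescribed white face degrees. They hold uniformly over all degree sequences, bounded or not, and over all $g\leq\theta n$, where $\theta>0$ depends only on $m$.

The proof solves the discrete string equation by a linear recursion, whose large orders are governed by the Airy series. We deduce that, in this range, an $m$-hypermap is a constellation with probability $\sim m^{-2g}$ if and only if $g=o(n)$, and we compute the correction in linear genus.
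\end{abstract}

\section{Introduction}

Constellations are the maps that encode transitive factorisations of a permutation. The planar ones were counted by Bousquet-M\'elou and Schaeffer \cite{BMS} for every list of face degrees. In positive genus, after Bender and Canfield \cite{BC} and Gao \cite{Gao}, Chapuy \cite{Ch} found the asymptotic number of $m$-constellations of fixed genus $g$ with face degrees in a fixed finite set. He also proved that $m$-hypermaps are asymptotically $m^{2g}$ times more numerous, a fact that Fang \cite{Fa} recovered from an exact identity. Recently Barhoumi, Gharakhloo and Hayford \cite{BGH} treated, for $m=2$ and fixed genus, bounded degrees in prescribed proportions.

Less is known when the genus grows. Budzinski and Louf counted triangulations of linear genus up to a factor $e^{o(n)}$ \cite{BL1}, and proved the convergence of ratios of numbers of bipartite maps \cite{BL2}. Equivalents are known for maps with one face (see \cite{EFLW} and its references) and for the related intersection numbers \cite{Ag,EGGGL,GYZ}.

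This article removes the two main restrictions of \cite{Ch} at once. The face degrees are arbitrary and individually prescribed, and the genus may be as large as a positive fraction of the size. We also find where the factor $m^{2g}$ stops being correct. The fraction that we reach is small and not explicit: we do not cover all genera.

Several of our tools are classical. The string equation comes from the method of orthogonal polynomials \cite{BIZ}. We solve it by a formal version of the Airy parametrix \cite{DKMVZ}, and identify the solution by a uniqueness argument of Baker--Akhiezer type \cite{Kr}. The Airy coefficients also drive the asymptotics in \cite{EGGGL}, and our function $A$ is the instanton action predicted in \cite{MSW}. The main new point is an error bound that is a product over the faces. It is what makes the estimates uniform in the degrees.

\section{Definitions and main results}

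The integer $m\geq2$ is fixed. Unless the genus is also fixed, the positive constants $c,C$ and those implicit in $O,\lesssim,\asymp$ depend only on $m$.

An \emph{$m$-hypermap} is a map on a closed oriented surface whose faces are properly coloured in black and white, black faces having degree $m$ and white faces a degree divisible by $m$. It is an \emph{$m$-constellation} if its vertices can be labelled by $\mathbb Z/m\mathbb Z$ so that labels increase by one clockwise around each black face. Maps are rooted at an edge. For a partition $\mu=(\mu_1,\dots,\mu_\ell)$ of $n$, let $h_g(\mu)$ and $c_g(\mu)$ count the hypermaps and the constellations of genus $g$ with white faces of degrees $m\mu_1,\dots,m\mu_\ell$. Put
\[
p_i=(m-1)\mu_i,\quad M=(m-1)n,\quad v_g=M-\ell+2-2g,\quad \gamma_i=\binom{m\mu_i-1}{\mu_i}.
\]
These maps have $n$ black faces and $v_g$ vertices. We always assume $p_i\geq2$. This only excludes white digons when $m=2$, and adding $j$ of those multiplies both counts by $\binom{n+j}{j}$. The planar formula of \cite{BMS} is
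\begin{equation}\label{planar}
c_0(\mu)=h_0(\mu)=\frac{m}{m-1}\,\frac{M!}{v_0!}\,\frac{\gamma_1\cdots\gamma_\ell}{|\Aut\mu|}.
\end{equation}

Let $\sh(x)=\sinh(x/2)/(x/2)$, and define
\begin{gather*}
L(\omega)=\frac1{m-1}\log\frac{\sh(\omega)^m}{\sh(\frac\omega m)\,\sh(\omega-\frac\omega m)^{m-1}},\qquad
Q_p(\omega)=\int_0^\omega e^{p(L(\omega)-L(s))}ds,\\
f(\omega)=v_g\log\omega+\sum_i\log Q_{p_i}(\omega)-M\log Q_1(\omega),\qquad
\Delta=\sum_i p_i\Big(1-\frac{Q_1}{Q_{p_i}}\Big).
\end{gather*}

\begin{theorem}\label{main}
There is $\theta=\theta(m)>0$ such that the following holds uniformly over all $\mu$ and all $2\leq g\leq\theta n$. The function $f'$ has a smallest positive zero $\omega$, which satisfies $(g/n)^{1/2}\lesssim\omega\lesssim(g/n)^{1/4}$, and
\begin{align*}
c_g(\mu)&=c_0(\mu)\,\frac{v_0!}{v_g!}\;
\frac{e^{f(\omega)}\sqrt{\Delta(\omega)/f''(\omega)}}{4\pi m^{3/2}\sinh\frac{\omega}{2m}\,\sinh\frac\omega2}\,\big(1+O(g^{-1/2})\big),\\
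h_g(\mu)&=m^{2g-1}c_0(\mu)\,\frac{v_0!}{v_g!}\;
\frac{e^{f(\omega)}\sqrt{\Delta(\omega)/f''(\omega)}}{4\pi m^{3/2}\sinh^2\frac{\omega}{2m}}\,\big(1+O(g^{-1/2})\big).
\end{align*}
\end{theorem}

In bounded genus the answer depends on the largest faces. Let $\mathcal X$ be the set of sequences $x_1\geq x_2\geq\dots\geq0$ with $\sum x_i^2\leq1$, which is compact for coordinatewise convergence. Put
\[
\sigma^2=\sum_ip_i(p_i-1),\qquad \mathbf x(\mu)=\big((p_i-1)/\sigma\big)_i\in\mathcal X .
\]
Let $\mathcal I_g(x_1,\dots,x_\ell)=\sum_d\langle\tau_{d_1}\cdots\tau_{d_\ell}\rangle_g\prod x_i^{d_i}$ be the generating polynomial of the Witten--Kontsevich intersection numbers. If $\mathbf x$ has $\ell$ nonzero entries and $\sum x_i^2=1$, set $W_g(\mathbf x)=\mathcal I_g(\mathbf x)/(\sum x_i)^{2g+\ell-3}$.

\begin{theorem}\label{fixed}
Fix $g\geq1$. Then $W_g$ extends to a continuous positive function on $\mathcal X$, and $W_g(0)=2^{g/2-1}\sqrt\pi\,t_g$, where $t_g$ is the constant of \cite{BC}. As $n\to\infty$, uniformly in $\mu$,
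\[
c_g(\mu)\sim c_0(\mu)\Big(\frac{v_0^2\,\sigma}{m}\Big)^gW_g(\mathbf x(\mu)),\qquad h_g(\mu)\sim m^{2g}c_g(\mu).
\]
\end{theorem}

Every sequence of genera has a subsequence that is constant or tends to infinity. Hence the two theorems give an equivalent throughout the range $g\leq\theta n$, and they imply:

\begin{theorem}\label{proba}
Let $n\to\infty$ with $g\leq\theta n$ and $\mu$ arbitrary. A uniform $m$-hypermap of genus $g$ and type $\mu$ is a constellation with probability
\[
\frac{c_g(\mu)}{h_g(\mu)}\sim\frac1{m^{2g}}\cdot\frac{\sh(\omega/m)}{\sh(\omega)},
\]
where $\omega=0$ if $g\leq1$. This is equivalent to $m^{-2g}$ if and only if $g=o(n)$.
\end{theorem}

For $m=2$, a map with even faces is thus bipartite with probability $\sim4^{-g}/\cosh(\omega/4)$.

\section{The string equation.}

We mark the white faces by commuting variables $\eps_1,\dots,\eps_\ell$ with $\eps_i^2=0$. All functions take values in the algebra they generate. We write $[\eps]$ for the coefficient of $\eps_1\cdots\eps_\ell$, and put $U(x)=\sum_i\eps_ix^{m\mu_i}/\mu_i$.

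Let $s_\lambda\{E\}$ be the Schur function specialised so that the complete symmetric functions have generating series $E$, and let $\mathrm{ct}(\square)$ be the content of a box. Define
\begin{align*}
\tau^c(N)&=\sum_\lambda s_\lambda\{e^{U(x^{1/m})}\}\,s_\lambda\{e^x\}\prod_{\square\in\lambda}(N+\mathrm{ct}(\square))^m,\\
\tau^h(N)&=\sum_\lambda s_\lambda\{e^{U(x)}\}\,s_\lambda\{e^{x^m}\}\prod_{\square\in\lambda}(N+\mathrm{ct}(\square)/m).
\end{align*}
The Frobenius formula (see \cite[Section 2]{Fa}) gives
\begin{align*}
F^c:=[\eps]\log\tau^c&=\frac{|\Aut\mu|}n\sum_gc_g(\mu)N^{v_g},\\
F^h:=[\eps]\log\tau^h&=\frac{|\Aut\mu|}n\sum_gm^{1-2g}h_g(\mu)N^{v_g}.
\end{align*}
We treat both families together, with the conventions
\begin{align*}
\text{constellations:}&\quad F=F^c,\quad\kappa=1,\quad \alpha_j=\lceil\tfrac jm\rceil-\tfrac jm-\tfrac{m-1}{2m};\\
\text{hypermaps:}&\quad F=F^h,\quad\kappa=\tfrac1m,\quad\alpha_j=0 .
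\end{align*}
The sequence $\alpha$ is $m$-periodic with mean zero. Set $w_j=N+j/m+\alpha_j$ and
\begin{equation}\label{Z}
Z(N)=F\big(N+\tfrac1{2m}+\tfrac\kappa2\big)-F\big(N+\tfrac1{2m}-\tfrac\kappa2\big).
\end{equation}
The \emph{string equation} for a sequence $(R_j)_{j\in\mathbb Z}$ is
\begin{equation}\label{string}
R_j=w_j+\sum_i\eps_i\,[\mathbf e_{j-1}]X^{m\mu_i-1}\mathbf e_j,
\end{equation}
where $X\mathbf e_j=\mathbf e_{j+1}+R_jR_{j-1}\cdots R_{j-m+2}\,\mathbf e_{j-m+1}$. Since the $\eps_i$ are nilpotent, it has a unique solution, and $R_j$ is a polynomial in finitely many $w_i$ with $i$ near $j$.

\begin{lemma}\label{lem:string}
We have $[\eps]\log(R_1\cdots R_m)=Z(N+1)-Z(N)$.
\end{lemma}

\begin{proof}
Take $N=N_0:=-\alpha_0$, so that $w_0=0$, and consider the bilinear form
\[
\langle P,P^*\rangle=\sum_{s\geq0}w_1\cdots w_s\,\big([x^s]Pe^{U(x)}\big)\big([y^s]P^*e^{y^m}\big).
\]
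At $\eps=0$ its Gram matrix is triangular with nonzero diagonal. So there are monic biorthogonal polynomials $P_j,P_j^*$, with invertible norms $\nu_j=\langle P_j,P_j^*\rangle$. They contain only powers congruent to $j$ modulo $m$.

Let $\mathsf Dx^s=w_sx^{s-1}$. Since $w_{s+m}=w_s+1$, multiplication by $x$ is adjoint to $\mathsf D+y^{m-1}$, and multiplication by $y$ is adjoint to $\mathsf D+U'(x)/m$. The first fact gives $xP_j=P_{j+1}+(\nu_j/\nu_{j-m+1})P_{j-m+1}$. The second, applied to $\langle P_j,yP^*_{j-1}\rangle$, shows that $\nu_j/\nu_{j-1}$ satisfies \eqref{string}. Hence $\nu_j/\nu_{j-1}=R_j$ for large $j$.

Now divide each minor of the Gram matrix by its value at $\eps=0$, and apply the Cauchy--Binet and Jacobi--Trudi formulas. For hypermaps, the leading $j\times j$ minor is $\tau^h(j/m)$. For constellations, the leading $j\times j$ minor of the block of indices divisible by $m$ is $\tau^c(j)$. In both cases $[\eps]\log\nu_{mj}=Z(N_0+j)$. The lemma therefore holds at $N=N_0+j$ for all large $j$. Both of its sides are rational in $N$.
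\end{proof}

\section{A linear recursion for the string equation.}

Replace $N$ by $t/\hbar$, $\eps_i$ by $\eps_i\hbar^{p_i-1}$ and $R_j$ by $R_j/\hbar$. Equation \eqref{string} keeps its form, with $w_j=t+\hbar(j/m+\alpha_j)$. We now solve it in power series of $\hbar$.

\subsection{The curve.}

For a parameter $r>0$, put $u=z^m$ and
\[
t=r-\sum_i\eps_i\gamma_ir^{p_i},\quad x(z)=z+r^{m-1}z^{1-m},\quad y(z)=\frac rz+\sum_i\eps_i\big[x(z)^{m\mu_i-1}\big]_{>0},
\]
where $[\cdot]_{>0}$ keeps the positive powers of $z$. At infinity, $y=U'(x)/m+t/z+O(z^{-m-1})$. Let $S$ be the primitive of $my\,dx$ such that $S=U(x)+mt\log x+O(1/u)$ at infinity. Then $S-mt\log z$ is a Laurent polynomial in $u$, and near $z=0$,
\begin{equation}\label{Szero}
S=(m-1)x^{m/(m-1)}+mt\log z+\text{holomorphic}.
\end{equation}
Derivatives and shifts in $t$ are taken at fixed $x$. The function $\partial_tS-m\log z$ is a Laurent polynomial that is bounded at $0$ and vanishes at infinity. Hence
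\begin{equation}\label{dtS}
\partial_tS=m\log z .
\end{equation}

Up to rotation, $x'$ vanishes only at the point $z_c>0$ where $u=(m-1)r^{m-1}$, and $x$ vanishes only at a point $z_h$ where $u=-r^{m-1}$. Near $z_c$, let $\iota$ be the involution that preserves $x$, and use the odd coordinate $\omega=m\log(z/\iota z)$. Solving $x(z)=x(\iota z)$ gives, with $a=\omega/2m$,
\begin{equation}\label{param}
u=r^{m-1}e^{\omega/2}\,\frac{\sinh(m-1)a}{\sinh a},\qquad x^m=\mathrm{const}\cdot\big(re^{L(\omega)}\big)^{m-1}.
\end{equation}
Let $A=S\circ\iota-S$. By \eqref{dtS} we have $\partial_tA=-\omega$, and $A$ vanishes when $\omega=0$. At fixed $x$ the product $re^{L(\omega)}$ is constant. Integrating by parts, we get $A=\int_0^\omega\big(t(re^{L(\omega)-L(s)})-t(r)\big)ds$, that is,
\begin{equation}\label{A}
A=rB_1(\omega)-\sum_i\eps_i\gamma_ir^{p_i}B_{p_i}(\omega),\qquad B_p:=Q_p-\omega .
\end{equation}
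Note that $L=\omega^2/8m+O(\omega^4)$, $B_p=p\,\omega^3/12m+O(\omega^5)$ and $B_p'=pL'Q_p$.

\subsection{Two local conditions.}

Consider formal expressions $\Psi=e^{S/\hbar}x'(z)^{-1/2}\chi(z)$. Here $\chi/z^j$ is a power series in $\hbar$, whose coefficients are rational in $u$ with poles only at $0$, $\infty$, $z_c^m$ and $z_h^m$. Let $\mathcal W_j$ be the space of those satisfying the two conditions below. In each of them, $\mathcal O$ denotes the germs that are holomorphic in $x$.

\subsubsection*{The condition at $z_c$.}
The function $\Xi=(3A/4)^{2/3}$ is holomorphic in $x$, with a simple zero. The equation $\hbar^2\mathfrak a''(\Xi)=\Xi\,\mathfrak a(\Xi)$ has a formal solution \cite[\S9.7]{DLMF} with
\begin{gather*}
\mathfrak a=\Xi^{-1/4}e^{-A/2\hbar}\,\mathcal U,\qquad\hbar\mathfrak a'=-\Xi^{1/4}e^{-A/2\hbar}\,\mathcal V,\\
\mathcal U=1+\sum_{k\geq1}(6k-1)e_k\Big(\frac{-\hbar}A\Big)^k,\qquad \mathcal V=1-\sum_{k\geq1}(6k+1)e_k\Big(\frac{-\hbar}A\Big)^k,
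\end{gather*}
where
\[
e_k=\frac{\Gamma(k+\frac16)\Gamma(k+\frac56)}{2\pi(6k-1)\,k!},\qquad 6ke_k=\frac{\Gamma(k)}{2\pi}\big(1+O(1/k)\big).
\]
We require that $\Psi\in e^{(S+S\circ\iota)/2\hbar}\big(\mathcal O[[\hbar]]\,\mathfrak a+\mathcal O[[\hbar]]\,\hbar\mathfrak a'\big)$.

This means that $\hat\chi=(\omega/x')^{1/2}\chi$ equals $g_0\mathcal U+g_1\mathcal V$, with $g_0$ even, $g_1$ odd, and both holomorphic in $\omega$. The Wronskian identity $\mathcal U\cdot(\mathcal V\circ\iota)+(\mathcal U\circ\iota)\cdot\mathcal V=2$ gives
\[
2(g_0+g_1)=\hat\chi\cdot(\mathcal U+\mathcal V)\circ\iota+(\hat\chi\circ\iota)(\mathcal V-\mathcal U).
\]
So the condition says that $\chi-\sum_{k\geq1}\hbar^k\mathcal A_k\chi$ is holomorphic at $z_c$, where
\begin{equation}\label{Ak}
\mathcal A_k\chi=e_kA^{-k}\big(\chi+(-1)^k\,6k\sqrt{-\iota'}\;\chi\circ\iota\big).
\end{equation}

\subsubsection*{The condition at $z_h$.}
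Let $E=x\partial_x$, and let $\mathcal N_j(E)\in1+E^{-1}\mathbb C[[E^{-1}]]$ be the Stirling expansion of
\[
\prod_{i=0}^{m-1}\frac{\Gamma(1+(E-i)/m)}{\Gamma(1+(E-i)/m+\alpha_{j-i})}.
\]
No power of $E$ appears in front, because $\alpha$ has mean zero. The coefficients of $E^{-s}$ in $\mathcal N_j^{\pm1}$ are at most $C^ss!$ in modulus, and
\begin{equation}\label{N}
(E+m\alpha_j)\,\mathcal N_j(E)=E\,\mathcal N_{j-1}(E-1).
\end{equation}
On $\chi$, the operator $E$ acts as $\hbar^{-1}\Theta+\tilde E$, where $\Theta=mxy$ and $\tilde E=(x')^{1/2}E\,(x')^{-1/2}$. Hence
\begin{equation}\label{Einv}
E^{-1}=\sum_{i\geq0}\hbar^{i+1}(-\Theta^{-1}\tilde E)^i\,\Theta^{-1}
\end{equation}
is well defined. We require that $\Psi\in\mathcal N_j(E)\big(e^{S/\hbar}\mathcal O[[\hbar]]\big)$.

Write the action of $\mathcal N_j^{-1}$ on $\chi$ as $1-\sum_{k\geq1}\hbar^k\mathcal H_k$. The condition says that $\chi-\sum\hbar^k\mathcal H_k\chi$ is holomorphic at $z_h$. For hypermaps, $\mathcal H_k=0$.

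\begin{lemma}\label{closure}
Let $Y$ act on $\mathcal W_j$ as $\frac\hbar m\partial_x+\hbar\alpha_j/x$. Then $x\mathcal W_j\subset\mathcal W_{j+1}$ and $Y\mathcal W_j\subset\mathcal W_{j-1}$. The shift $t\mapsto t+\hbar$ preserves $\mathcal W_0=\mathcal W_m$.
\end{lemma}

\begin{proof}
The conditions on the location of the poles are clear, using \eqref{dtS} for the shift.

At $z_c$, stability under $x$ and $Y$ follows from the Airy equation. The shift multiplies the exponential prefactor by an element of $\mathcal O[[\hbar]]$, and replaces $\Xi$ by $\Xi+\hbar s$ with $s\in\mathcal O[[\hbar]]$. As a function of $s$, the vector $(\mathfrak a,\hbar\mathfrak a')(\Xi+\hbar s)$ solves a linear system with matrix $\left(\begin{smallmatrix}0&1\\ \Xi+\hbar s&0\end{smallmatrix}\right)$. Its fundamental matrix is entire in $(s,\Xi,\hbar)$, so the condition is preserved.

At $z_h$, \eqref{N} gives $Y\mathcal N_j=\mathcal N_{j-1}\frac\hbar m\partial_x$ and $x\mathcal N_j=\mathcal N_{j+1}(x+m\alpha_{j+1}\partial_x^{-1})$. The operator $\partial_x^{-1}$ preserves $e^{S/\hbar}\mathcal O[[\hbar]]$, because $y(z_h)$ is invertible. Finally, $\mathcal N_j$ commutes with the shift.
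\end{proof}

\subsection{The solution.}

At each order in $\hbar$, the two conditions prescribe the principal parts of $\chi$ at $z_c$ and $z_h$ in terms of lower orders. So there is a unique $\Psi_j\in\mathcal W_j$ for which $\chi/z^j$ is regular at $0$ and equals $1$ at infinity. For the same reason:
\begin{quote}
$(*)$\quad an element of $\mathcal W_j$ with $\chi=O(z^j)$ at $0$ and $\chi=O(z^{j-m})$ at infinity is zero.
\end{quote}
Let $\mathsf h_j=1+O(\hbar)$ be the value of $\chi/z^j$ at $0$ for $\Psi_j$. For $I\subset\{1,\dots,\ell\}$, write $\eps_I$, $\gamma_I$ for products over $I$, and put $j_I=\sum_{i\in I}(p_i-1)-k$. Rescaling $z$ by $r^{(m-1)/m}$ shows that, for $k\geq1$,
\[
[\hbar^k]\log\mathsf h_0=\sum_I\Phi_{k,I}\,\gamma_I\,\eps_I\,r^{j_I}
\]
for some numbers $\Phi_{k,I}$. We normalise the coefficients of $Z$ by
\[
D_k=\frac{v!\,[N^v]Z}{(M-1)!\,\gamma_1\cdots\gamma_\ell},\qquad v=M-\ell-k .
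\]

\begin{proposition}\label{exact}
If $k\geq1$ and $v\geq1$, then
\begin{equation}\label{extract}
D_k=\sum_Ij_I\,\Phi_{k,I}\frac{\Gamma(M-k-|I|)}{\Gamma(M)}=\sum_I\frac{j_I\,\Phi_{k,I}}{\Gamma(k+|I|)}\int_0^\infty\frac{b^{k+|I|}}{(1+b)^M}\frac{db}b .
\end{equation}
\end{proposition}

\begin{proof}
Put $R_j=r\mathsf h_j/\mathsf h_{j-1}$. Lemma~\ref{closure} and $(*)$ give
\[
x\Psi_j=\Psi_{j+1}+R_j\cdots R_{j-m+2}\Psi_{j-m+1}.
\]
Thus $x$ acts on the $\Psi_j$ as $X$ does, and we may write $U'(x)\Psi_j/m=\sum_iu_i\Psi_i$. At infinity, $(Y-U'/m)\Psi_j$ has leading term $w_jz^{j-1}$. At $0$, $Y\Psi_j$ has leading term $r\mathsf h_jz^{j-1}$. Hence, by $(*)$,
\[
Y\Psi_j=w_j\Psi_{j-1}+\sum_{i\geq j-1}u_i\Psi_i .
\]
Comparing leading terms at $0$ gives $R_j=w_j+u_{j-1}$, which is \eqref{string}.

By \eqref{dtS} and $(*)$ we also have $\Psi_0(t+\hbar)=\Psi_m(t)$. By \eqref{Szero}, near $z=0$,
\[
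\Psi_0=\mathfrak h(t)\,e^{(m-1)x^{m/(m-1)}/\hbar}\,x^{-(mt/\hbar+m/2)/(m-1)}\,(1+O(u)),
\]
where $\log\mathfrak h-\log\mathsf h_0$ involves only the powers $\hbar^{-1}$ and $\hbar^0$. Since $x^{-m/(m-1)}\sim u/r^m$, we obtain
\[
\mathfrak h(t+\hbar)/\mathfrak h(t)=r^m\mathsf h_m/\mathsf h_0=R_1\cdots R_m .
\]

By Lemma~\ref{lem:string}, the series $[\eps]\log\mathfrak h-\hbar^{M-\ell}Z(t/\hbar)$ is then invariant under the shift, so its coefficients do not depend on $t$. Its coefficient of $\hbar^k$ is a multiple of $t^v$, and therefore vanishes. It remains to apply Lagrange inversion: at fixed $t$, if $I'$ is the complement of $I$,
\[
[\eps_{I'}]\,r^{j_I}=j_I\,\gamma_{I'}\,\frac{(v+|I'|-1)!}{v!}\,t^v .\qedhere
\]
\end{proof}

\section{The large orders of the recursion.}

\subsection{The contribution of one face.}

We use the odd coordinate $\zeta=(12mB_1(\omega))^{1/3}=\omega+O(\omega^3)$, so that $|B_1|$ is constant on circles $|\zeta|=\rho$. Let $q_p(\zeta)=B_p/B_1$. This is an even function with $q_p(0)=p$. Let $b_\rho\asymp\rho^2$ be the value of $B_1/\omega$ at $\zeta=\rho$.

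\begin{lemma}\label{face}
There are $\rho_0,\delta>0$ such that, for all $p\geq2$ and $0<\rho\leq\rho_0$, with $\lambda=p\rho^2$:
\begin{itemize}
\item[(i)] $\rho q_p'(\rho)/q_p(\rho)\asymp\lambda$, and hence $pe^{c\lambda}\leq q_p(\rho)\leq pe^{C\lambda}$.
\item[(ii)] $|q_p(\rho e^{i\varphi})|\leq q_p(\rho)\,e^{-c\lambda\sin^2\varphi}$.
\item[(iii)] On the polydisc $|\log(\zeta/\rho)|,|\log(b/b_\rho)|\leq\delta$, the function $1+bq_p$ has no zero, and
\[
\log\frac{1+bq_p}{(1+b)^p}=O(\lambda\min(1,\lambda)),\qquad\frac{bq_p}{1+bq_p}=O(\min(1,\lambda)).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\mathsf d_s=L(\omega)-L(s\omega)$. Then
\[
\frac{q_p}p=\int_0^1\!\!\int_0^1e^{p\tau\mathsf d_s}\,\frac{\omega\,\mathsf d_s}{B_1}\,ds\,d\tau .
\]
Both $\mathsf d_s/\zeta^2$ and $\omega\mathsf d_s/B_1$ are $1-s^2$ times a real analytic function of $\zeta^2$ that is positive at $0$, uniformly in $s$. At $\zeta=\rho$, the logarithm of the double integral is convex in $p$. Its $p$-derivative is the mean of $\tau\mathsf d_s$ for the measure defined by the integrand. This mean is $\asymp\rho^2$ at $p=0$, hence for all $p\geq0$. It follows that $\rho q_p'/q_p$ is the sum of a term $\asymp\lambda$ and a term $O(\rho^2)$.

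At $\zeta=\rho e^{i\varphi}$ we have $\mathrm{Re}\,\mathsf d_s\leq(1-c\sin^2\varphi)\,\mathsf d_s(\rho)$, while $|\omega\mathsf d_s/B_1|$ grows by a factor at most $e^{C\rho^2\sin^2\varphi}$. Therefore $|q_p(\rho e^{i\varphi})|\leq q_p(\rho)e^{(C\rho^2-c\lambda)\sin^2\varphi}$. This proves (i) and (ii) for $p$ larger than a constant. For the remaining $p$, they follow from $q_p=p+p(p-1)\zeta^2/20m+O(\zeta^4)$.

For (iii), write $1+bq_p=1-\tilde b+\tilde b\,Q_p/\omega$, where $\tilde b=b\omega/B_1=1+O(\delta)$. As $\lambda\to\infty$, Laplace's method gives $Q_p\sim e^{pL}\sqrt{2\pi m/p}$ in a fixed sector. For bounded $\lambda$, the function $Q_p/\omega=\int_0^1e^{p\mathsf d_s}ds$ is at least $1$ at $\zeta=\rho$, and varies by $O(\delta)$. So for small $\delta$ we always have $|Q_p/\omega|\geq\frac12$, $\log(Q_p/\omega)=O(\lambda)$ and $1+bq_p=(1+O(\delta))Q_p/\omega$. This proves (iii) for $\lambda\geq1$. For $\lambda\leq1$, use in addition $q_p=p(1+O(\lambda))$ and $bp=O(\lambda)$.
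\end{proof}

From now on we decrease $\rho_0$ whenever needed.

\subsection{A bound that is a product over the faces.}

Put $\eta(\omega)=d\log u/d\omega$ and $\psi(\omega)=e^{\omega/2m}\sqrt{\eta(\omega)\eta(-\omega)}$, so that $\eta(0)=\psi(0)=\frac12$. Write $B=\rho^3/12m$.

\begin{proposition}\label{large}
For all $0<\rho\leq\rho_0$, $k\geq1$ and $I$,
\[
\Big|\frac{\Phi_{k,I}}{\Gamma(k+|I|)}-\frac1{2\pi}\Res_{\omega=0}\frac{\psi\prod_{i\in I}q_{p_i}}{B_1^k}\,d\omega\Big|\leq\frac{C\rho}k\,B^{-k}\prod_{i\in I}q_{p_i}(\rho).
\]
\end{proposition}

\begin{proof}
Take $r=1$ and rename $\gamma_i\eps_i$ as $\eps_i$. Norms are taken coefficient by coefficient in $\eps$, and $\ll$ compares coefficients. Put
\[
\Lambda=\Big(1-\sum_i\eps_iq_{p_i}(\rho)\Big)^{-1},\qquad\mathfrak m_k=\Gamma(k)(\Lambda/B)^k .
\]
The series $\chi=1+\sum_{k\geq1}\hbar^k\chi_k$ of $\Psi_0$ is given by $\chi_0=1$ and $\chi_k=\chi_k^c+\chi_k^h$, where
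\begin{equation}\label{rec}
\chi_k^c=\Pi^c\sum_{j=1}^k\mathcal A_j\chi_{k-j},\qquad\chi_k^h=\Pi^h\sum_{j=1}^k\mathcal H_j\chi_{k-j}.
\end{equation}
Here $\Pi^c$ and $\Pi^h$ take the principal part, in the variable $u$, at $m-1$ and at $-1$. Let $\|\cdot\|_c$ and $\|\cdot\|_h$ be the normalised $L^2$ norms on the circles $|\zeta|=\rho$ and $|u+1|=\frac19$.

\emph{The projections.} The operator $\Pi^c$ differs from the principal part in $\zeta$ by an integral operator with a kernel holomorphic in a fixed bidisc. This difference has norm $O(\rho)$, so $\Pi^c$ is bounded for $\|\cdot\|_c$. Away from $u=m-1$, Cauchy's formula gives $|\Pi^c\phi|\leq C\rho\|\phi\|_c$. The operator $\Pi^h$ has norm one for $\|\cdot\|_h$, and $|\Pi^h\phi|\leq C\|\phi\|_h$ at $u=0$ and near $u=m-1$.

\emph{The operators $\mathcal A_j$.} By \eqref{A} and Lemma~\ref{face}(ii), $|A^{-j}|\ll(\Lambda/B)^j$ on $|\zeta|=\rho$. Since $\iota$ acts as $\zeta\mapsto-\zeta$, we get $\|\mathcal A_j\phi\|_c\ll C\mathfrak m_j\|\phi\|_c$.

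\emph{The operators $\mathcal H_j$.} We have $\Theta=m(1+1/u)(1+\sum\eps_iy_i(u))$, where
\[
\gamma_iy_i(u)=\sum_{s<\mu_i}\binom{m\mu_i-1}su^{\mu_i-s}=u\sum_{s<\mu_i}\binom{m\mu_i-2-s}{\mu_i-1-s}(1+u)^s .
\]
The last binomial coefficients are at most $\gamma_i$. So $|y_i|\leq2\leq q_{p_i}(\rho)$ for $|u+1|\leq\frac13$, and $|\Theta^{-1}|\ll C\Lambda$ on the annulus $\frac1{9e}\leq|u+1|\leq\frac e9$.

By \eqref{Einv}, the term $E^{-s}$ contributes to $\mathcal H_j$ at most $2^j$ products, each with $j$ factors $\Theta^{-1}$ and $j-s$ factors $\tilde E$. The operator $\tilde E$ does not raise the order of a pole, so $\chi_k^h$ has a pole of order at most $k$. For $j\leq k$, apply Cauchy's estimates on the annulus $e^{-j/k}\leq9|u+1|\leq e^{j/k}$. Each $\tilde E$ costs a factor $Ck$. On the circles of this annulus, the norm of $\chi^h_{k-j}$ is at most $e^j\|\chi^h_{k-j}\|_h$. Since $s!\,k^{j-s}\leq k^{j-1}$, we obtain
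\[
\|\mathcal H_j\chi_{k-j}\|_h\ll C^jk^{j-1}\Lambda^j\big(\rho\|\chi_{k-j}^c\|_c+\|\chi^h_{k-j}\|_h\big),
\]
where the last factor is replaced by $1$ when $j=k$.

\emph{Induction.} Let $a_k$ be the least number such that $\|\chi_k^c\|_c\ll a_k\mathfrak m_k$ and $\|\chi_k^h\|_h\ll a_k\rho\,\mathfrak m_k/k$. We use the inequalities
\begin{equation}\label{conv}
\sum_{j=1}^{k-1}\Gamma(j)\Gamma(k-j)\leq C\frac{\Gamma(k)}k,\qquad k^j\,\Gamma(k-j)\leq C^j\,\Gamma(k)\quad(j<k).
\end{equation}
With \eqref{rec} and $B\asymp\rho^3$, they give $a_k\leq C+C(k^{-1}+\rho^2)\max_{j<k}a_j$. So $a_k$ is bounded when $\rho_0$ is small. The same estimates then give
\[
\|\chi_k^h\|_h\ll C\rho^3\mathfrak m_k/k,\qquad\|\chi_k^c-\Pi^c\mathcal A_k1\|_c\ll C\mathfrak m_k/k,\qquad|\chi_k(0)|\ll C\rho\,\mathfrak m_k .
\]
By iterating the first inequality of \eqref{conv}, the nonlinear terms of $[\hbar^k]\log\chi(0)$ are $\ll C\rho^2\mathfrak m_k/k$. Hence, up to an error $\ll C\rho\,\mathfrak m_k/k$,
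\[
[\hbar^k]\log\mathsf h_0=-\Res_{\omega=0}\,(\mathcal A_k1)\frac{du}u=-(-1)^k\frac{\Gamma(k)}{2\pi}\Res_{\omega=0}A^{-k}\sqrt{-\iota'}\,\eta\,d\omega .
\]
Finally $-\iota'=e^{-\omega/m}\eta(-\omega)/\eta(\omega)$, so that $\sqrt{-\iota'}\,\eta=\psi(-\omega)$. Changing $\omega$ into $-\omega$ turns the last expression into $\frac{\Gamma(k)}{2\pi}\Res A^{-k}\psi\,d\omega$. Its coefficient of $\eps_I$ is the stated main term.
\end{proof}

\section{The saddle point and the final asymptotics.}

\subsection{A double integral.}

Define
\[
G(b,\zeta)=k\log\frac b{B_1}+\sum_i\log\frac{1+bq_{p_i}}{(1+b)^{p_i}},\qquad J(b,\zeta)=\sum_i(p_i-1)\frac{bq_{p_i}}{1+bq_{p_i}}-k .
\]
Summing Proposition~\ref{large} over $I$ in \eqref{extract} gives, for every $\rho\leq\rho_0$,
\begin{equation}\label{double}
D_k=\frac1{2\pi}\int_0^\infty\frac{db}b\oint_{|\zeta|=\rho}\psi\,Je^G\,\frac{d\omega}{2\pi i}+O\Big(\frac\rho k\int_0^\infty\big((J+2k)e^G\big)(b,\rho)\,\frac{db}b\Big).
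\end{equation}

Let $\beta=B_1/Q_1$, $\pi_i=B_{p_i}/Q_{p_i}$ and $K(\omega)=M\beta-\sum_i\pi_i$. Let $f_k$ be the function $f$ with $v_g$ replaced by $M-\ell-k$. Indices $1$ and $2$ on $G$ denote derivatives in $\log B_1$ and in $\log b$. On the curve $b=B_1/\omega$, the identity $B_p'=pL'Q_p$ gives
\begin{equation}\label{curve}
G=f_k,\qquad G_1=-G_2=\omega f_k'=K-k,\qquad K=\frac13\sum_i\pi_i\,\frac{\zeta q_{p_i}'}{q_{p_i}} .
\end{equation}
At $\zeta=\rho$, put $\lambda_i=p_i\rho^2$. Then $\pi_i\asymp\min(1,\lambda_i)$ by Lemma~\ref{face}(i), and $1-\pi_i=\omega/Q_{p_i}\leq e^{-c\lambda_i}$ by Jensen's inequality. Hence
\begin{equation}\label{K}
K\asymp\sum_i\lambda_i\min(1,\lambda_i),\qquad M\rho^4\lesssim K\lesssim M\rho^2 .
\end{equation}

\begin{proposition}\label{saddle}
For real $1\leq k\leq cM$, the equation $K(\omega)=k$ has a unique solution $\omega_k$ with $0<\zeta\leq\rho_0$. Put
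\[
T_k=\frac{e^{f_k}}{2\pi}\sqrt{\frac{\Delta}{Q_1L'f_k''}}\quad\text{at }\omega=\omega_k .
\]
Then $T_k\asymp e^{f_k(\omega_k)}/\omega_k$ and $d\log\omega_k/dk\asymp1/k$. Moreover
\begin{equation}\label{slow}
\frac{d\log T_k}{dk}=-\log\omega_k+O(1/k),
\end{equation}
and for integer $k$,
\begin{equation}\label{Dk}
D_k=T_k\big(\psi(\omega_k)-(-1)^k\psi(-\omega_k)+O(k^{-1/2})\big).
\end{equation}
\end{proposition}

\begin{proof}
A solution exists by \eqref{K}. Consider any solution $\zeta=\rho$. By \eqref{curve}, $(b_\rho,\rho)$ is a critical point of $G$, and there
\[
J=\sum_ip_i(\pi_i-\beta)=\omega\Delta/Q_1\asymp k/\rho^2,
\]
because $\sum(p_i-1)\pi_i\asymp K/\rho^2$. On the polydisc of Lemma~\ref{face}(iii), we have $G-k\log(b/B_1)=O(k)$ and $J=O(k/\rho^2)$. So all derivatives of $G$ are $O(k)$ on a smaller polydisc.

\emph{Decay in $b$.} With $s=b/(1+b)$ and $v=M-\ell-k\geq1$,
\[
e^{G(b,\rho)}=B^{-k}s^k\cdot(1-s)^v\prod_i\big(1-s+sq_{p_i}(\rho)\big).
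\]
The part after the dot is log-concave in $s$. Bounding it by its tangent at the critical point $s=\beta$ gives
\begin{equation}\label{tail}
e^{G(b,\rho)}\leq e^{f_k(\omega)}\big((s/\beta)\,e^{1-s/\beta}\big)^k .
\end{equation}
Each $bq_{p_i}/(1+bq_{p_i})$ is concave in $s$, so $J(b,\rho)+2k\lesssim k\rho^{-2}(1+s/\beta)$. We have $db/b=ds/(s(1-s))$. The range $s\geq\frac12$ is negligible, since $e^G/(1-s)$ is also log-concave and is exponentially small at $s=\frac12$. Hence the error term in \eqref{double} is $O(e^{f_k}\rho^{-1}k^{-1/2})$. The part $|\log(b/b_\rho)|>\delta$ of the main integral is $O(e^{f_k}\rho^{-1}e^{-ck})$.

\emph{Decay in $\zeta$.} Let $|\log(b/b_\rho)|\leq\delta$ and $\zeta=\rho e^{i\varphi}$. Lemma~\ref{face}(ii) and the bounds on $\pi_i$ give
\[
1+b|q_{p_i}(\zeta)|\leq\big(1+bq_{p_i}(\rho)\big)\exp\big(-c\lambda_i\min(1,\lambda_i)\sin^2\varphi\big).
\]
By \eqref{K}, it follows that $|e^G|\leq e^{G(b,\rho)-ck\sin^2\varphi}$. Expanding $Je^G$ term by term gives the same bound for it, with an extra factor $Ck/\rho^2$.

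\emph{The Hessian.} These bounds show that $G_{11}\asymp k$ and $-G_{22}\asymp k$ at the critical point. Let $\dot K=\beta K'/L'$ and $\chi_*=\beta/(\omega L')$ be the derivatives of $K$ and $\log\omega$ with respect to $\log B_1$. Differentiating $G_1=-G_2=K-k$ along the curve gives
\[
G_{12}^2-G_{11}G_{22}=\dot K(\dot K-\chi_*G_{22}).
\]
Since $G_{22}=\sum\pi_i(1-\pi_i)-M\beta(1-\beta)$ and $d\log B_{p_i}/d\log B_1=p_i\beta/\pi_i$,
\[
\dot K-\chi_*G_{22}=M\beta(1-\beta)-\beta\sum_ip_i(1-\pi_i)=\beta J .
\]
Thus $\beta^2JK'/L'=G_{12}^2-G_{11}G_{22}\asymp k^2$, and $\omega K'\asymp k$. This proves the uniqueness of $\omega_k$ and the estimate of its derivative.

Since $K'=\omega f_k''$, we have $2\pi T_k=e^{f_k}\sqrt{J/(L'K')}\asymp e^{f_k}/\omega_k$. Along the curve, $K$ and $\omega\Delta/Q_1$ are analytic, and are $O(k)$ and $O(k/\rho^2)$, in a fixed neighbourhood of $\log\rho$. Cauchy's estimates then give \eqref{slow}.

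\emph{Conclusion.} On the circle, $d\omega/2\pi i=(\beta/L')\,d(\arg B_1)/2\pi$. By Laplace's method, the neighbourhood of $\zeta=\rho$ contributes
\[
\frac1{2\pi}\,\frac{\psi Je^{f_k}\,\beta/L'}{\sqrt{G_{12}^2-G_{11}G_{22}}}\,\big(1+O(k^{-1/2})\big)=T_k\big(\psi(\omega_k)+O(k^{-1/2})\big).
\]
The $q_p$ are even and $B_1$ is odd. So $\zeta=-\rho$ contributes the same quantity, with $\psi(\omega_k)$ replaced by $(-1)^{k+1}\psi(-\omega_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}.}

Let $k=2g-1$, and define $d_j$ by
\[
\sum_jd_j\omega^j=\frac{\omega\,e^{-\omega/2m}}{2\sinh(\kappa\omega/2)},
\]
so that $|d_j|\leq C^{j+1}$. Equation~\eqref{Z} gives $F'=\sum_jd_j\,\partial_N^jZ$. With \eqref{planar}, this yields
\begin{equation}\label{invert}
\frac{v_0!}{m\,v_g!}\sum_{j=0}^{k+1}d_jD_{k-j}=
\begin{cases}c_g(\mu)/c_0(\mu)&(\kappa=1),\\ m^{1-2g}h_g(\mu)/c_0(\mu)&(\kappa=1/m).\end{cases}
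\end{equation}

By \eqref{planar}, $D_{-1}=m$ and $D_0=\frac12$. Jensen's inequality gives $Q_p/\omega\geq(Q_1/\omega)^p$, so $T_k\gtrsim\omega_k^{-k-1}$. The last two terms of the sum are therefore $O((C\omega_k)^kT_k)$.

For the other terms, integrating \eqref{slow} gives
\[
T_{k-j}=T_k\,\omega_k^j\,e^{O(j^2/k)}\quad(j\leq k/2),\qquad T_{k-j}\leq(1+j)^C\,T_k\,\omega_k^j\quad(j<k).
\]
Also $\omega_{k-j}=\omega_k(1+O(j/k))$ for $j\leq k/2$. If $\theta$ is small then so is $\omega_k$, and the terms decay geometrically. As $k$ is odd, \eqref{Dk} gives, with $\omega=\omega_k$,
\begin{align*}
\sum_jd_jD_{k-j}&=T_k\Big(\sum_jd_j\omega^j\big(\psi(\omega)+(-1)^j\psi(-\omega)\big)+O(k^{-1/2})\Big)\\
&=T_k\,\frac{\omega\sqrt{\eta(\omega)\eta(-\omega)}}{\sinh(\kappa\omega/2)}\,\big(1+O(k^{-1/2})\big).
\end{align*}
By \eqref{slow} we may replace $\omega_kT_k$ by $T_{2g-2}$ and $\omega_k$ by $\omega_{2g-2}$. The latter is the smallest positive zero of $f'$, and \eqref{K} gives its bounds.

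It remains to simplify. With $a=\omega/2m$, we have
\[
Q_1=\frac{2(m-1)\sinh a\,\sinh ma}{\sinh(m-1)a},\qquad\eta(\omega)=\frac12+\frac{(m-1)\coth(m-1)a-\coth a}{2m}.
\]
The first formula holds because both sides vanish at $0$ and solve $Q'=1+L'Q$. The second follows from \eqref{param}. The addition formula for $\coth$ now gives
\[
L'Q_1=4m\sinh^2\!a\;\eta(\omega)\eta(-\omega).
\]
Substituting this in \eqref{invert} proves both formulas of Theorem~\ref{main}.\qed

\section{Bounded genus and special cases.}

\subsection{Proof of Theorem~\ref{fixed}.}

Fix $g\geq1$, let $k=2g-1$, and let $\rho$ correspond to $\omega_k$. Constants may now depend on $g$. By \eqref{K}, the $\lambda_i$ are bounded and $\rho^2\asymp1/\sigma\to0$. Hence $T_k\asymp\sigma^g$, and $D_{k-j}=o(\sigma^g)$ for $j\geq1$. By \eqref{invert}, both $c_g(\mu)$ and $m^{-2g}h_g(\mu)$ are equal to
\begin{equation}\label{red}
c_0(\mu)\,v_0^{2g}\,\big(D_k+o(\sigma^g)\big)/m,
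\end{equation}
with the $D_k$ of the corresponding family. By compactness, we may assume that $\mathbf x(\mu)\to\mathbf x\in\mathcal X$.

\subsubsection*{The leading part of the recursion.}
In \eqref{rec}, drop $\chi^h$, replace $\sqrt{-\iota'}$ by $1$, and replace $\Pi^c$ by the principal part in $\zeta$. Call the result $\tilde\chi_k$, and put $\tilde\Phi_k=-\frac12\Res\tilde\chi_k\,d\zeta$. Each change is $O(\rho)$ in the norms of Proposition~\ref{large}. So $[\hbar^k]\log\mathsf h_0-\tilde\Phi_k\ll C\rho^2\mathfrak m_k$, and this difference contributes $O(\rho T_k)$ to $D_k$. The series $\tilde\Phi_k$ is the same for both families.

Write $q_p=p+\sum_{d\geq1}q_{p,d}\,\zeta^{2d}$. The formula $B_p=\omega\int_0^1(e^{p\mathsf d_s}-1)ds$ shows that $q_{p,d}$ is a polynomial in $p$ of degree $d+1$. It is divisible by $p(p-1)$, and its leading coefficient is $m^{-d}$ times a positive absolute constant. Since $A=(\zeta^3/12m)(1-\sum\eps_iq_{p_i})$, counting powers of $\zeta$ shows that $m^{-k}\tilde\Phi_k$ is a linear combination, with absolute coefficients, of the terms
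\begin{equation}\label{mono}
\Big(1-\sum_i\eps_ip_i\Big)^{-k-s}\prod_{a=1}^s\sum_i\eps_iq_{p_i,d_a},\qquad d_a\geq1,\quad\sum_ad_a=3g-2 .
\end{equation}

\subsubsection*{Passing to the limit.}
By \eqref{extract}, the term \eqref{mono} contributes to $D_k$ the quantity
\[
\frac1{\Gamma(k+s)}\int_0^\infty b^{k+s}\prod_i\frac{1+bp_i}{(1+b)^{p_i}}\sum_{i_1,\dots,i_s\text{ distinct}}\hat J\,\prod_a\frac{q_{p_{i_a},d_a}}{1+bp_{i_a}}\,\frac{db}b,
\]
where
\[
\hat J=\sum_i\frac{bp_i(p_i-1)}{1+bp_i}+\sum_a\frac{p_{i_a}-1}{1+bp_{i_a}}-k .
\]
The probability measures $\sum_i\sigma^{-2}p_i(p_i-1)\,\delta_{p_i/\sigma}$ converge weakly to
\[
\nu=\Big(1-\sum x_i^2\Big)\delta_0+\sum x_i^2\,\delta_{x_i}.
\]
Put $b=y/\sigma$. The product over $i$ tends to $\exp\int x^{-2}(\log(1+xy)-xy)\,d\nu(x)$. The first sum in $\hat J$, divided by $\sigma$, tends to $\int y(1+xy)^{-1}d\nu(x)>0$. The sum over the $i_a$, suitably scaled, tends to the integral of a nonnegative function against $\nu^{\otimes s}$, from which repetitions of an index $i$ with $x_i>0$ are removed.

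Since $|q_{p_i,d}|\rho^{2d}\lesssim q_{p_i}(\rho)-p_i$, the integrand is $O(\rho\,(J+2k)e^G)$ at $(b,\rho)$. So \eqref{tail} justifies dominated convergence. Counting powers of $\sigma$ and $m$, we find that
\[
D_k/\sigma^g\longrightarrow m^{1-g}\,\tilde W_g(\mathbf x),
\]
where $\tilde W_g$ depends neither on $m$ nor on the family. Every point of $\mathcal X$ is a limit of points $\mathbf x(\mu)$ with $n\to\infty$, so a diagonal argument shows that $\tilde W_g$ is continuous.

Each term \eqref{mono} has a nonnegative limit. This limit is positive for $s=1$ when $\mathbf x\neq0$, and for $d_1=\dots=d_s=1$ when $\mathbf x=0$.

\subsubsection*{Identification and positivity.}
We use Okounkov's theorem on gluings of large polygons \cite{Ok,OP} (see also \cite{Ya}). In our notation it states that, for $m=2$, fixed $\ell$, and $\mu_i\to\infty$ in fixed proportions,
\[
h_g(\mu)\sim2^g\,h_0(\mu)\,n^{3-\ell}\,\mathcal I_g(\mu).
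\]
Comparing with \eqref{red} shows that $\tilde W_g=W_g$ on finitely supported unit vectors, which are dense in $\mathcal X$.

In the same regime, let $\phi_I(p)$ be the part of degree $3g-2+|I|$ of the polynomial $[\eps_I]\tilde\Phi_k$. The first formula in \eqref{extract} shows that
\[
\phi_{\{1,\dots,\ell\}}+\sum_{|I|<\ell}\phi_I\cdot\Big(\sum_{i\in I}p_i\Big)M^{\ell-|I|-1}
\]
is a positive multiple of $M\,\mathcal I_g(p)=\mathcal I_g(p,0)$. A term with $|I|<\ell$ has degree less than $\ell-|I|$ in the variables outside $I$, so it contains no monomial divisible by $p_1\cdots p_\ell$. Take $\ell=s$ and extract $\prod_ap_a^{d_a+1}$. We see that the coefficient of \eqref{mono} is a positive multiple of $\langle\tau_0\tau_{d_1+1}\cdots\tau_{d_s+1}\rangle_g$, which is positive. Hence $\tilde W_g>0$ on $\mathcal X$, and \eqref{red} gives the two equivalents.

Finally take $m=2$ and $\mu=(2,\dots,2)$. These are bipartite quadrangulations, for which $c_g/c_0\sim(t_g/t_0)\,\ell^{5g/2}$ with $t_0=2/\sqrt\pi$ \cite{BC}. Here $\sigma^2=2\ell$ and $v_0\sim\ell$, which gives the value of $W_g(0)$.\qed

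\subsection{Degree sets.}

Our estimates are uniform in $\mu$, so they can be summed over all partitions with parts in a given set $D$, finite or infinite. In particular, whenever $g=o(n)$, there are asymptotically $m^{2g}$ times more hypermaps than constellations with degree set $mD$ (with $1\notin D$ if $m=2$).

For $D=\{d\}$ and fixed $g$, Theorem~\ref{fixed} reads
\[
\frac{c_g(\mu)}{c_0(\mu)}\sim\frac{t_g}{t_0}\left(\frac{\sqrt{2(m-1)}\,[(m-1)d-1]^{5/2}}{m\,d^2}\right)^gn^{5g/2},
\]
in agreement with \cite{Ch}. The $m$-constellations of size $n$ without degree restriction are in bijection with the $(m+1)$-constellations of type $(1^n)$ and the same genus \cite{BMS}. They too are therefore counted in every genus $g\leq\theta(m+1)\,n$.

\subsection{Larger genus.}

We expect Theorem~\ref{main} to remain true whenever $g\to\infty$ and $v_g\geq\epsilon n$ for a fixed $\epsilon>0$. We have not proved this. Our argument needs the circle $|\zeta|=\rho$ to stay in a fixed small neighbourhood of the branch point, and this is what limits $\theta$.

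\end{document}
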